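\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Stability of Chapman--Jouguet detonations]
{Long-time stability and logarithmic delay of Chapman--Jouguet detonations for the reactive Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Adapting the method of Nguyen and Zumbrun for large boundary layers, we determine the long-time behavior of unsupported detonations in a viscous, heat-conducting, reacting gas. Such a wave consists of a Chapman--Jouguet profile, which is sonic and decays only algebraically on the burnt side, and an attached rarefaction. Allowing both to have arbitrary amplitude, we prove that spectral stability of the profile implies nonlinear stability of the composite wave in $H^1$, and that the front speed converges to the Chapman--Jouguet speed $s$. If the rarefaction is nontrivial and the perturbation of the fresh gas is localized, the front is located at $st-K\log t+o(\log t)$, with an explicit $K>0$ that does not depend on the kinetics. We verify the spectral condition for small heat release and slow ignition-type kinetics, so that in this regime the results are unconditional.
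\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A combustible gas admits steady detonations only at speeds above or equal to a minimal one, at which the burnt gas is exactly sonic relative to the front. The \emph{Chapman--Jouguet (CJ) hypothesis} asserts that a detonation which is not pushed from behind selects this speed. The adjustment to the rear state is then made by a rarefaction, the \emph{Taylor wave}, whose head travels with the front \cite{Ta,FD}. We ask whether this picture follows from the time-dependent equations of a viscous reacting gas.

Our main result reduces the question, for data near the composite wave, to an eigenvalue condition on the detonation profile alone. The difficulties come from the sonic end state. The profile decays like $|x|^{-1}$, so that the usual construction of an analytic Evans function near the origin fails, and the two waves never separate.

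\subsection{Equations and assumptions}
In Lagrangian coordinates the equations are
\begin{equation}\label{rNS}
\begin{aligned}
v_t-u_x&=0,\\
u_t+p_x&=(\mu u_x/v)_x,\\
c_v\theta_t+pu_x&=(\kappa\theta_x/v)_x+\mu u_x^2/v+qr(\theta)z,\\
z_t&=(d\,z_x/v^2)_x-r(\theta)z,
\end{aligned}
\end{equation}
with $p=R\theta/v$. The unknowns are specific volume, velocity, temperature and reactant fraction. We write $U=(v,u,\theta)$ and $W=(U,z)$, and abbreviate \eqref{rNS} as $W_t=\cN(W)$. We put $\gamma=1+R/c_v$, and denote by $S=c_v\log\theta+R\log v$ the entropy and by $a=(\gamma p/v)^{1/2}$ the sound speed. We assume:
\medskip

(A) $R,c_v,\mu,\kappa,d,q$ are positive constants. The rate $r$ is smooth, zero for $\theta\le\theta_i$, and positive for $\theta>\theta_i$.
\medskip

\noindent Let $\bar W(x-st)$ be a smooth traveling wave, with $\bar v,\bar\theta$ bounded away from zero and with limits $W_-=(U_-,0)$ and $W_+=(U_+,1)$. Our hypotheses on it are:
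\medskip

(H1) $\theta_+<\theta_i<\theta_-$ and $a(U_+)<s=a(U_-)$.
\medskip

(H2) $\bar W(\xi)-W_-$ does not decay exponentially as $\xi\to-\infty$.
\medskip

\noindent Condition (H1) defines a CJ detonation, and (H2) excludes only the exceptional orbits in the strong unstable manifold of $W_-$. On the existence of profiles see \cite{GS,HR} and Theorem \ref{thm-weak} below. Set $\jb\xi=(1+\xi^2)^{1/2}$ and
\[
m=\frac{p_-}{sc_v},\qquad \mathbf e=\Big(-\frac1s,1,m\Big),\qquad
\beta=\mu+\frac{\kappa m^2}{\theta_-}=\mu+\frac{(\gamma-1)\kappa}{\gamma c_v}.
\]

\begin{lemma}\label{lem-profile}
Assume (A), (H1), (H2). Then $v_+>v_-$, and for some $\rho>0$ and $0\le k\le3$,
\[
\begin{aligned}
&|\partial_\xi^k(\bar W-W_+)|\le Ce^{-2\rho\xi},&&\xi\ge0,\\
&|\partial_\xi^k(\bar U-U_-)|\le C\jb\xi^{-1-k},\quad|\partial_\xi^k\bar z|\le Ce^{-2\rho|\xi|},&&\xi\le0.
\end{aligned}
\]
Near $-\infty$ one has $\bar u'>0$ and
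$\bar U-U_-=\frac{2\beta}{(\gamma+1)|\xi|}(\mathbf e+o(1))$.
\end{lemma}

\begin{proof}
Put $h=u-u_-$ and $Y=z+d\,z'/(sv^2)$. Integrating the conservation laws and using $s^2v_-=\gamma p_-$, we get $v=v_--h/s$ and
\begin{equation}\label{ode}
\begin{aligned}
\mu h'&=R(\theta-\theta_--mh)+h^2,& d\,z'&=sv^2(Y-z),\\
\kappa\theta'/v&=-sc_v(\theta-\theta_--mh)+\tfrac s2h^2-qs Y,& sY'&=r(\theta)z.
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{comb}
\mu h'+\frac{(\gamma-1)\kappa}{sv}\theta'=\frac{\gamma+1}2h^2-(\gamma-1)qY.
\end{equation}
Since $s^2v_+-\gamma p_+=-(\gamma+1)sh_+$, (H1) gives $h_+<0$. Near $+\infty$ we have $Y=1$, and the other three equations have a hyperbolic sink at $W_+$.

At $W_-$ the linearization is block triangular. The $(z,Y)$ block is a saddle, and the $(h,\theta)$ block has one zero and one negative eigenvalue. On a center manifold in $\{z=Y=0\}$ we have $\theta'=(m+O(h))h'$, so \eqref{comb} becomes $(\beta+O(h))h'=\frac{\gamma+1}2h^2$. The profile is exponentially asymptotic to a solution of this equation, which is nonzero by (H2). The assertions follow.
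\end{proof}

We next describe the Taylor wave. For $0<a\le s$ let $U^r(a)$ be the state with sound speed $a$ on the curve $S=S_-$, $du=-a\,dv$ through $U_-$, and let $W^r=(U^r,0)$. Fix $a_b\in(0,s]$. The rear state is $U^r(a_b)$, its temperature is $\theta_b$, and the strength of the wave is $b_*=s-a_b$.

Fix a smooth function $b_0$, equal to $-1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$, whose derivative is first nondecreasing and then nonincreasing. For a large length $\ell$ define $b$ and the composite wave $W^a$ by
\begin{equation}\label{ansatz}
\begin{gathered}
b_t+bb_\xi=0,\qquad b(0,\xi)=b_*b_0(\xi/\ell),\\
W^a(t,\xi)=\bar W(\xi)+W^r(s+b(t,\xi))-W_-.
\end{gathered}
\end{equation}
Note that $W^a=\bar W$ for $\xi\ge-\ell$.

\subsection{Main results}
We write perturbations as $w=(\phi,\psi,\chi,\zeta)$, with gas part $w^g=(\phi,\psi,\chi)$ and parabolic part $w^{II}=(\psi,\chi,\zeta)$. The $L^2(\RR)$ norm is $\|\cdot\|$. The linearized operator
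\[
\cL=s\partial_\xi+d\cN(\bar W)
\]
acts in $L^2$ with domain $\{w\in H^1:w^{II}\in H^2\}$, and $\cL\bar W'=0$. Our \emph{stability criterion} is:
\medskip

(D) The only eigenvalue of $\cL$ in $\Re\lambda\ge0$ is $0$, and $\ker\cL=\operatorname{span}\bar W'$.
\medskip

\noindent It does not involve the Taylor wave.

\begin{theorem}[Nonlinear stability]\label{thm-stab}
Assume (A), (H1), (H2), (D), and let $0<a_b\le s$ with $\theta_b\ne\theta_i$. For every sufficiently large $\ell$ there is $\delta_0>0$ with the following property. If $\|W_0-W^a(0)\|_{H^1}\le\delta_0$, then \eqref{rNS} has a unique global strong solution with data $W_0$, and there is a $C^1$ function $X$, $X(0)=0$, such that $w(t,\xi)=W(t,X(t)+\xi)-W^a(t,\xi)$ satisfies
\begin{equation}\label{mainest}
\sup_{t\ge0}\|w\|_{H^1}^2+\int_0^\infty\big(\|w_\xi\|^2+|\dot X-s|^2\big)dt
\le C_\ell\|w(0)\|_{H^1}^2+C\ell^{-1/4}.
\end{equation}
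Moreover $\dot X(t)\to s$ and, with $a^T(y)=\max\{a_b,\min\{y,s\}\}$,
\begin{equation}\label{conv}
\sup_x\big|W(t,x)-\bar W(x-X(t))-W^r(a^T(x/t))+W_-\big|\to0
\end{equation}
as $t\to\infty$. If $a_b=s$, then $W^a=\bar W$ and the last term of \eqref{mainest} is absent.
\end{theorem}

\begin{theorem}[Position of the front]\label{thm-lag}
In Theorem \ref{thm-stab}, suppose also that $a_b<s$ and $\xi w(0,\xi)\in H^1(0,\infty)$. Then
\[
X(t)=st-K\log t+o(\log t),
\]
where
\[
K=\frac{6s\beta v_-}{(\gamma+1)(v_+-v_-)\big((\gamma+1)p_-+(\gamma-1)p_+\big)}.
\]
\end{theorem}

Thus $K$ is independent of $r$, $d$, the strength of the Taylor wave, and the data.

To state a case in which (D) can be proved, fix $U_-$, $s=a(U_-)$ and $R,c_v,\mu,\kappa,d$. Fix also $-1<H_1<H_2<0$ and a smooth function $r_0$ that vanishes on $(-\infty,H_1]$, is positive elsewhere, and equals $1$ on $[H_2,\infty)$. For $k,\eps>0$ set
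\begin{equation}\label{weak}
\tilde\eps=\frac{(\gamma+1)\eps}\beta,\qquad
q=\frac{(\gamma+1)\eps^2}{2(\gamma-1)},\qquad
r(\theta)=ks\tilde\eps\,r_0\Big(\frac{\theta-\theta_-}{m\eps}\Big).
\end{equation}

\begin{theorem}[Spectral stability]\label{thm-weak}
If $k$ is sufficiently small and $0<\eps\le\eps_0(k)$, then \eqref{rNS}, \eqref{weak} has a profile satisfying (H1), (H2) and (D). Theorems \ref{thm-stab} and \ref{thm-lag} therefore apply to it, for Taylor waves of any strength with $\theta_b\neq\theta_i$.
\end{theorem}

\subsection{Discussion and open problems}
Nonlinear stability of viscous \emph{overdriven} detonations, $a(U_-)>s$, was proved by Tan and Tesei \cite{TT} for small heat release, and by Texier and Zumbrun \cite{TZ} at any amplitude under an Evans function condition; see also \cite{LRTZ,Z}. These arguments require noncharacteristic end states. Stability of CJ waves has been studied for scalar combustion models, for example in \cite{Le,Li}. We know of no earlier nonlinear stability theorem for a CJ wave of \eqref{rNS}, with or without a Taylor wave.

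The closest results on sonic waves concern nonreacting models. Howard \cite{Ho}, using \cite{HZ}, showed that spectral stability implies nonlinear stability for a single sonic shock of a $2\times2$ parabolic system. Huang, Wang and Zhang \cite{HWZ1} treated a sonic shock with an attached rarefaction for a scalar law with cubic flux. In their subsequent work on a system \cite{HWZ2}, as in the work of Kang, Vasseur and Wang \cite{KVW} on weak Navier--Stokes waves, shock and rarefaction belong to different families and separate.

Our starting point is the scheme of Nguyen and Zumbrun \cite{NZ}, which descends from \cite{MaZ}. A nonlinear damping estimate, made insensitive to amplitude by a Goodman-type weight \cite{Go}, bounds high norms by a low norm. The low norm is then controlled through the spectral condition. In \cite{NZ} the second step uses pointwise Green function bounds, which are not available here. Instead we strengthen the first step until the low norm is the \emph{localized} one
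\[
|w|_*^2=\int_\RR\jb\xi^{-5/2}|w|^2d\xi.
\]
This is possible because the tail of the profile and the Taylor wave are both expansive, so that they contribute with a good sign to the relative entropy, as in \cite{NYZ}.

The key observation is that the sonic degeneracy then helps. A steady change of front speed would force a perturbation growing linearly at $-\infty$, and such a perturbation has infinite dissipation. For this reason $|w|_*$ can be estimated by a compactness argument, with no low-frequency expansion.

Several further ingredients have precedents. The passage from resolvent bounds to local energy decay resembles that for wave equations \cite{MST}. The feedback law for the shift, and its combination with a Poincar\'e inequality in Section \ref{sec-weak}, follow \cite{KV,KVW}. The logarithm comes from the $t^{-3/2}$ decay of the Dirichlet heat kernel, as does Bramson's delay for KPP fronts \cite{Br,HNRR}.

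Three questions remain open. The first is to determine the range of validity of (D), which we prove only for \eqref{weak} and which is expected to fail at large activation energy \cite{FD,Z}. The second is to allow large perturbations, including steep initial rarefactions. The third is to replace $o(\log t)$ by a convergent term.

\section{Local bounds on the resolvent}

\subsection{The moving frame and the sonic conservation law}
Fix $\pi\in C_c^\infty((-1,1);\RR^4)$ with $\int\pi\cdot\bar W'=1$, and put
\[
\eta(w)=-\int\pi\cdot w\,d\xi,\qquad \cL_\pi w=\cL w+\eta(w)\bar W'.
\]
The front position is defined by $\dot X=\sigma:=s+\eta(w)$, $X(0)=0$. In the variable $\xi=x-X(t)$, system \eqref{rNS} reads $\partial W=\cN(W)$, where $\partial:=\partial_t-\sigma\partial_\xi$.

With $h=u-u_-$, define
\begin{equation}\label{nj}
\begin{aligned}
n&=sh+\big[v(p-p_-)+(\gamma-1)(\tfrac12h^2+qz)\big]/v_-,\\
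j&=\big[(\gamma-1)h(p-p_-)-s(p-p_-)(v-v_-)-s(\gamma-1)(\tfrac12h^2+qz)\big]/v_-\\
&\quad-\Big(s+\frac{(\gamma-1)h}{v_-}\Big)\frac{\mu u_\xi}v
-\frac{\gamma-1}{v_-}\Big(\frac{\kappa\theta_\xi}v+\frac{qd\,z_\xi}{v^2}\Big).
\end{aligned}
\end{equation}
Combine the conservation laws for $v$, $u$ and $c_v\theta+\frac12u^2+qz$ with the coefficients $-p_-/v_-$, $s-(\gamma-1)u_-/v_-$ and $(\gamma-1)/v_-$. Since $s^2v_-=\gamma p_-$, the result is
\begin{equation}\label{sonic}
n_t+(j-\eta n)_\xi=0.
\end{equation}
The inviscid part of $j$ has no term linear in $U-U_-$; this expresses the CJ condition. By the Rankine--Hugoniot relations, $j=0$ at $W_+$ and
\begin{equation}\label{nplus}
n_+:=n(W_+)=-(v_+-v_-)\big((\gamma+1)p_-+(\gamma-1)p_+\big)/v_-<0.
\end{equation}

\subsection{Solutions of finite dissipation}
We shall repeatedly use Hardy's inequality and its pointwise companion,
\begin{equation}\label{hardy}
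\int\jb\xi^{-2}|w|^2+\sup_\xi\jb\xi^{-1}|w|^2\le C\big(\|w'\|^2+|w|_*^2\big).
\end{equation}

\begin{lemma}\label{lem-liou}
Assume (D). Let $\Re\lambda\ge0$ and $\lambda w=\cL_\pi w$, where $w'$ and $(w^{II})''$ belong to $L^2(\RR)$ and $w\in L^2(0,\infty)$. Then $w=0$.
\end{lemma}

\begin{proof}
In $\cL w$ the coefficients of the undifferentiated gas variables are $O(\jb\xi^{-2})$. By \eqref{hardy}, the last equation therefore gives $(\lambda+r(\bar\theta))\zeta\in L^2$. Hence $\zeta\in L^2(\RR)$. Write $\eta=\eta(w)$.

If $\lambda\ne0$, the other equations give $w\in L^2$. Then $w-\eta\bar W'/\lambda$ lies in $\ker(\lambda-\cL)$ and vanishes by (D). Applying $\eta(\cdot)$, we get $\eta(1+1/\lambda)=0$. So $\eta=0$ and $w=0$.

If $\lambda=0$, linearization of \eqref{sonic} shows that $dj[w]-\eta n(\bar W)$ is constant. As $dj[w]\in L^2(0,\infty)$, the constant is $-\eta n_+$. For $\xi<0$, \eqref{nj} and Lemma \ref{lem-profile} give
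\[
|dj[w]|\le C\big(\jb\xi^{-1}|w|+|\zeta|+|w'|\big)\in L^2(-\infty,0),
\]
while $n(\bar W)\to0$ at $-\infty$. Hence $\eta n_+=0$, and $\eta=0$ by \eqref{nplus}.

Thus $\cL w=0$. Integrating the linearized conservation laws from $+\infty$, we find that $w$ defines a polynomially bounded solution of the variational equation of \eqref{ode}. The limiting matrix at $-\infty$ has one positive, one zero and two negative eigenvalues. By roughness of exponential dichotomies \cite{Co}, for small $c>0$ the solutions that are $O(e^{c|\xi|})$ at $-\infty$ form a plane, which contains a line of exponentially decaying solutions. By (H2), that line and $\bar W'$ span the plane. So $w\in L^2$, and (D) makes $w$ a multiple of $\bar W'$. Since $\eta=0$, the multiple is zero.
\end{proof}

\subsection{The local estimate}
For $L\ge1$ let $\|\cdot\|_L$ denote the norm of $L^2(-L,L)$. On the space $\mathcal X_L=\{w\in H^1(\RR):w^{II}\in H^2(-L,L)\}$ define
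\[
D_L(w)=\|w'\|^2+\|(w^{II})''\|_L^2+\int_0^L|w|^2.
\]

\begin{proposition}\label{prop-res}
Assume (D) and let $\epsilon>0$. If $L$ is large enough, then
\begin{equation}\label{res}
|w|_*^2\le\epsilon D_L(w)+L\|(\lambda-\cL_\pi)w\|_L^2
\end{equation}
for all $\Re\lambda\ge0$ and all $w\in\mathcal X_L$.
\end{proposition}

\begin{proof}
Otherwise there are $L_k\to\infty$, $\Re\lambda_k\ge0$ and $w_k$ such that
\[
|w_k|_*=1,\qquad D_{L_k}(w_k)\le1/\epsilon,\qquad\|(\lambda_k-\cL_\pi)w_k\|_{L_k}\to0.
\]
A subsequence converges locally uniformly to a function $w$. By \eqref{hardy}, $|w_k|^2\le C\jb\xi$, so dominated convergence gives $|w|_*=1$. The sequence $\lambda_kw_k$ is bounded in $L^2_{\rm loc}$, so $\lambda_k$ is bounded, and we may assume $\lambda_k\to\lambda$. By lower semicontinuity, $(\lambda,w)$ satisfies the hypotheses of Lemma \ref{lem-liou}. This contradicts $|w|_*=1$.
\end{proof}

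\section{Local bounds for the evolution problem}

To use \eqref{res} on a finite time interval, we must suppress the contribution of the final time. We do this with a convex weight. It is here that the absence of eigenvalues in the open half-plane is needed.

\begin{lemma}\label{lem-time}
Suppose \eqref{res} holds. There is $A=A(L)$ such that, if $\Gamma\in C^{1,1}(\RR)$, $\Gamma'\ge0$ and $0\le\Gamma''\le A^{-2}$, then
\[
\int e^{-2\Gamma}|V|_*^2\,dt\le\int e^{-2\Gamma}\Big(6\epsilon D_L(V)+11L\|V_t-\cL_\pi V\|_L^2\Big)dt
\]
for all $V\in L^2(\RR;\mathcal X_L)\cap H^1(\RR;L^2(-L,L))$ with compact support in $t$.
\end{lemma}

\begin{proof}
Choose Lipschitz functions $\vartheta_k(t)$, supported in $|t-kA|\le A$, with $\sum\vartheta_k^2=1$ and $\sum(\vartheta_k')^2\le CA^{-2}$. Let $\Gamma_k$ be the tangent to $\Gamma$ at $kA$. On the support of $\vartheta_k$ we have $e^{-2\Gamma}\le e^{-2\Gamma_k}\le e^{1-2\Gamma}$.

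Apply \eqref{res}, on the line $\Re\lambda=\Gamma_k'$, to the Fourier transform of $e^{-\Gamma_k}\vartheta_kV$. By Plancherel's theorem and summation over $k$,
\[
\int e^{-2\Gamma}|V|_*^2\le\int e^{1-2\Gamma}\Big(\epsilon D_L(V)+2L\|V_t-\cL_\pi V\|_L^2+CLA^{-2}\|V\|_L^2\Big).
\]
Since $\|V\|_L\le C_L|V|_*$, the last term is at most half the left side when $A$ is large.
\end{proof}

\begin{proposition}\label{prop-close}
Assume (D) and let $c_0,C_0>0$. For each sufficiently large $L$ there are $\delta_1,C>0$ with the following property. Let $V$ have the regularity of Lemma \ref{lem-time} on $[t_0,T]$, let $E$ be absolutely continuous, let $F\ge0$, and suppose that
\begin{gather}
c_0\|V\|^2\le E,\qquad E'+c_0D_L(V)\le C_0|V|_*^2+F,\label{hyp1}\\
\|V_t-\cL_\pi V\|_L^2\le\delta_1\big(D_L(V)+|V|_*^2\big).\label{hyp2}
\end{gather}
Then
\[
\sup_{[t_0,T]}E+\int_{t_0}^T|V|_*^2\le C\cE,\qquad\cE:=E(t_0)+\int_{t_0}^TF.
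\]
\end{proposition}

\begin{proof}
Take $t_0=0$ and $\epsilon=c_0/(24C_0)$, and let $L,A$ be as above. Gronwall's inequality gives
\begin{equation}\label{crude}
E(t)\le e^{C_1(t-t')}(E(t')+\cE),\qquad t'\le t,\quad C_1=C_0/c_0.
\end{equation}
Let $A_1>1$ be a large constant. If $T\le A_1+1$, then \eqref{crude} suffices. Otherwise put $T_1=T-A_1$, $\Gamma=(t-T_1)_+^2/(2A^2)$, and
\[
I_1=\int_0^Te^{-2\Gamma}|V|_*^2,\qquad I_2=\int_0^Te^{-2\Gamma}D_L(V).
\]
As $e^{-2\Gamma}$ is nonincreasing, \eqref{hyp1} yields
\begin{equation}\label{I12}
\sup_{[0,T_1]}E\le\cE+C_0I_1,\qquad c_0I_2\le\cE+C_0I_1.
\end{equation}
Apply Lemma \ref{lem-time} to $\min\{t,1,T-t\}V$, extended by zero. Use \eqref{hyp2}, and estimate the integrals over $[0,1]$ and $[T-1,T]$ by \eqref{crude}. This gives
\[
I_1\le6\epsilon I_2+22L\delta_1(I_1+I_2)+C_L\cE
+C_Le^{C_1A_1-(A_1-1)^2/A^2}\big(E(T_1)+\cE\big).
\]
Insert \eqref{I12}. The first term contributes $I_1/4$, and the remaining multiples of $I_1$ add up to at most $I_1/4$ if $A_1$ is large and $\delta_1$ is small. Hence $I_1\le C\cE$. This proves the claim on $[0,T_1]$, and \eqref{crude} extends it to $[0,T]$.
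\end{proof}

\section{Energy estimates}

Put $\tau=\ell+t$, and let $\cR=W^a_t-sW^a_\xi-\cN(W^a)$ be the residual of \eqref{ansatz}. Unless otherwise stated, constants in this section are independent of $L$ and $\ell$.

\begin{lemma}\label{lem-fan}
We have $0\le b_\xi\le C/\tau$, $|b|\le C\min\{1,|\xi|/\tau\}$ and $\|b_{\xi\xi}\|_{L^1}\le C/\tau$. The support of $b_\xi$ lies in $[-2\ell-b_*t,-\ell]$. The residual vanishes for $\xi\ge-\ell$, its first component is zero, $|\cR_4|\le C\tau^{-1}\jb\xi e^{-2\rho|\xi|}$, and
\begin{gather}
|\cR|\le C\big(|b_{\xi\xi}|+b_\xi^2+b_\xi\jb\xi^{-1}+|b|\jb\xi^{-2}\big),\label{respt}\\
\|\cR\|_{L^1}\le C\tau^{-1}\log\tau,\qquad\|\cR\|^2+\|b_{\xi\xi}\|^2\le C\tau^{-3/2}.\label{resint}
\end{gather}
\end{lemma}

\begin{proof}
Let $g=b_*b_0'$, evaluated at $\xi_0/\ell$, where $\xi=\xi_0+tb$. Then
\begin{equation}\label{bxi}
b_\xi=\frac g{\ell+tg},\qquad b_{\xi\xi}=\frac{\ell g'}{(\ell+tg)^3}.
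\end{equation}
The bounds on $b_\xi$ and $b$ follow, and $\|b_{\xi\xi}\|_{L^1}=2\max b_\xi$ by the monotonicity assumption on $b_0'$. Since $g\ge0$ is smooth, $|g'|\le C\sqrt g$. Thus $|b_{\xi\xi}|\le C\tau^{-1/2}$, which gives the $L^2$ bound.

The wave $W^r(s+b)$ solves the inviscid equations and $\bar W$ solves the full ones. Lemma \ref{lem-profile} therefore yields the pointwise bounds on $\cR$, and \eqref{resint} follows by integration.
\end{proof}

\subsection{Energy estimate I}

\begin{proposition}\label{prop-E1}
Assume (A), (H1), (H2) and $\theta_b\ne\theta_i$. There are $c_0,C_0>0$ such that the following holds for $L,\ell$ large and $\delta$ small. As long as $\|w\|_{H^1}\le\delta$, there is a functional $E$ with $E\ge c_0\|w\|_{H^1}^2$, $E(0)\le C_{L,\ell}\|w(0)\|_{H^1}^2$, and
\begin{equation}\label{E1}
E'+c_0\big(D_L(w)+\|w^{II}_{\xi\xi}\|^2\big)\le C_0|w|_*^2+C\tau^{-5/4}.
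\end{equation}
The last term is absent if $a_b=s$.
\end{proposition}

The proof occupies the rest of this subsection. We use $|\eta|\le C|w|_*$ without comment. Fix $R_0$ so large that $\bar W$ is close to $W_\pm$ for $\pm\xi\ge R_0$. In particular there is no reaction for $\xi\ge R_0$.

\subsubsection{Zeroth order estimate}\label{step-gas}
Write $\hat p=p-p^a$ and $\hat S=S-S^a$. The relative entropy is
\[
\cH=\tfrac12\psi^2+c_v\chi+p^a\phi-\theta^a\hat S
=\frac12\Big(\psi^2+\frac{\hat p^2}{a(U^a)^2}+\frac{\theta^a\hat S^2}{\gamma c_v}\Big)+O(|w^g|^3).
\]
With $w^\perp=(\psi-\hat p/a(U^a),\hat S)$, it follows that
\begin{equation}\label{perp}
a(U^a)\cH-\hat p\psi\ge c|w^\perp|^2-C|w^g|^3.
\end{equation}
Let $P$ and $Q$ be the remainders after first order in the Taylor expansions of $p(v,S)$ and $\theta(v,S)$ about $(v^a,S^a)$. Since $p(v,S)$ is strictly convex, $P\ge c(\phi^2+\hat S^2)$. The Gibbs relation gives
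\[
\partial\cH=\psi\,\partial\psi-\hat p\,\partial\phi+\chi\,\partial\hat S-P\,\partial v^a+Q\,\partial S^a.
\]
Substituting the equations for $W$ and $W^a$, we obtain
\begin{multline}\label{ident}
\partial\cH+(\hat p\psi-J)_\xi+u^a_\xi P+\frac\mu v\psi_\xi^2+\frac{\kappa\theta^a}{v\theta^2}\chi_\xi^2\\
=\eta\big(u^a_\xi\psi-v^a_\xi\hat p+S^a_\xi\chi\big)+\frac{q\chi}\theta\big(r(\theta)z-r(\theta^a)\bar z\big)+\mathrm{Err}.
\end{multline}
Here $J=\mu\psi(u_\xi/v-u^a_\xi/v^a)+\kappa\theta^{-1}\chi(\theta_\xi/v-\theta^a_\xi/v^a)$, and
\begin{multline*}
|\mathrm{Err}|\le C\big(|U^a_\xi||w^g||(\psi_\xi,\chi_\xi)|+|\chi|\psi_\xi^2+|\cR||w^g|\big)\\
+C\big(|U^a_{\xi\xi}|+|U^a_\xi|^2+|\eta||U^a_\xi|+qr(\theta^a)|\bar z|\big)|w^g|^2.
\end{multline*}

Multiply \eqref{ident} by $\omega=1+k_0(b+\min\{\xi_+,L\})$, with $k_0>0$ small, and integrate. Since $\partial\omega=-(\sigma+b)\omega_\xi$, the weight produces on the left the term
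\[
\int\omega_\xi\big((\sigma+b)\cH-\hat p\psi+J\big).
\]
On $R_0<\xi<L$ the flow is supersonic, so the integrand is at least $ck_0|w^g|^2-Ck_0|w^{II}_\xi|^2$. In the fan, $\sigma+b=a(U^a)+O(\delta+1/\ell)$. Moreover
\begin{equation}\label{uxi}
u^a_\xi=\bar u'+\frac{2v^r}{\gamma+1}b_\xi,
\end{equation}
and $\bar u'>0$ for $\xi\le-R_0$. Thus \eqref{perp} and the term $u^a_\xi P$ together control $\int b_\xi|w^g|^2$.

The shift terms are handled by
\[
|\eta|\int\omega|\bar W'||w|\le C|w|_*^2,\qquad
|\eta|\int b_\xi|w^g|\le C|\eta|\Big(\int b_\xi|w^g|^2\Big)^{1/2}.
\]
For $\mathrm{Err}$ we use Young's inequality, $\omega(|\bar W''|+|\bar W'|^2)\le C\jb\xi^{-3}$, $b_\xi^2\le Cb_\xi/\ell$, and Lemma \ref{lem-fan}. We arrive at
\begin{multline}\label{gas}
\frac d{dt}\int\omega\cH+c\int\big(\psi_\xi^2+\chi_\xi^2+b_\xi|w^g|^2\big)+c\int_0^L|w^g|^2\\
\le C|w|_*^2+C\int r(\theta)|\chi\zeta|+C\tau^{-1}\log\tau\,\|w\|_{L^\infty}.
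\end{multline}

\subsubsection{The reactant}\label{step-z}
We use a weight $\varpi$, equal to $\omega$ for $\xi\ge0$ and to $\exp\min\{\rho|\xi|,\Theta\}$ for $\xi\le0$, where
\[
\Theta=\begin{cases}\rho t&\text{if }\theta_b>\theta_i,\\
\rho'\big(\xi+2\ell+(s-a_b/2)t\big)_+&\text{if }\theta_b<\theta_i.\end{cases}
\]
We decrease $\rho$ if necessary and take $0<\rho'\ll\rho$. The weight is bounded at each time, and we claim that for $\xi\le-R_0$
\begin{equation}\label{varpi}
\partial\varpi+\frac{2d}{v^2}\frac{\varpi_\xi^2}\varpi\le r(\theta)\varpi,\qquad
\frac{r(\theta)}\varpi\le C\big(e^{-\rho|\xi|}+e^{-ct}\big).
\end{equation}
If $\theta_b>\theta_i$, this holds because $r(\theta)\ge c$ there. Let $\theta_b<\theta_i$. Where $\rho|\xi|\le\Theta$ we have $|b|\le C\rho'/\rho$, so again $r(\theta)\ge c$. Elsewhere $\partial\Theta+C\Theta_\xi^2\le0$. This proves the first inequality. For the second, note that $r(\theta)=0$ behind the fan, while $\Theta\ge\rho'a_bt/2$ for $\xi\ge-2\ell-b_*t$.

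The equation for $\zeta$ is
\[
\partial\zeta+r(\theta)\zeta-\Big(\frac d{v^2}\zeta_\xi\Big)_\xi
=\Big(d\,\bar z'\big(v^{-2}-(v^a)^{-2}\big)\Big)_\xi-\bar z\big(r(\theta)-r(\theta^a)\big)+\eta\bar z'-\cR_4.
\]
Multiply it by $\varpi\zeta$ and integrate. The coefficients on the right still decay exponentially after multiplication by $\varpi$. By \eqref{varpi} we gain
\[
c\int\varpi\big(\zeta_\xi^2+r(\theta)\zeta^2\big)+c\int_0^L\zeta^2,
\]
at the cost of $C|w|_*^2+C\tau^{-1}\|w\|_{L^\infty}$. This absorbs the coupling term in \eqref{gas} up to $C\int r\chi^2/\varpi$, to which \eqref{varpi} applies. With $E_0=\int(\omega\cH+\frac12\varpi\zeta^2)$ we obtain
\begin{equation}\label{E0}
E_0'+cD^0\le C|w|_*^2+Ce^{-ct}E_0+C\tau^{-1}\log\tau\,\|w\|_{L^\infty},
\end{equation}
where $D^0=\|w^{II}_\xi\|^2+\int(b_\xi|w^g|^2+r(\theta)\zeta^2)+\int_0^L|w|^2$.

\subsubsection{``Kawashima-type'' estimate}\label{step-K}
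Put $\Upsilon=\mu\phi_\xi/v$ and
\[
G=(|W^a_\xi|+|W^a_{\xi\xi}|)(|w^g|+|\eta|)+|\cR|,
\]
so that $\|G\|^2\le C(D^0+|w|_*^2+\tau^{-3/2})$. From $\partial\phi=\psi_\xi+\eta v^a_\xi$ and the momentum equation,
\begin{align*}
\partial\Upsilon&=(\mu\psi_\xi/v)_\xi+\mu(\psi_\xi v^a_\xi-\phi_\xi u^a_\xi)/v^2+\mu\eta v^a_{\xi\xi}/v,\\
\partial(\Upsilon-\psi)&=-(p/v)\phi_\xi+(R/v)\chi_\xi+O(|W^a_\xi||w_\xi|+G).
\end{align*}
The resulting term $|\bar W'|\phi_\xi^2$ is not small. Following \cite{NZ}, we absorb it with the bounded weight $\alpha=\exp(c_*\int_{-\infty}^\xi|\bar W'|)$.

Let $E_1=\int\alpha(\frac12\Upsilon^2-\psi\Upsilon)$, and use
\[
\partial(\tfrac12\Upsilon^2-\psi\Upsilon)=\Upsilon\,\partial(\Upsilon-\psi)-\psi\,\partial\Upsilon.
\]
The weight yields the dissipation $\frac12\sigma c_*\int\alpha|\bar W'|\Upsilon^2$, which dominates $C\int\alpha|\bar W'|\phi_\xi^2$ for large $c_*$. The pressure yields $c\int\alpha\phi_\xi^2$, which dominates $C\int\alpha b_\xi\phi_\xi^2$. Integrate $\alpha\psi(\mu\psi_\xi/v)_\xi$ by parts, and note that $|\eta|\int|v^a_{\xi\xi}\psi|\le C(|w|_*^2+\tau^{-2})$. Young's inequality now gives
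\begin{equation}\label{EK}
E_1'+c\|\phi_\xi\|^2\le C\big(D^0+|w|_*^2+\tau^{-3/2}\big).
\end{equation}

\subsubsection{Final estimates}\label{step-fin}
The last three equations have the form
\[
\partial w^{II}-B(v)w^{II}_{\xi\xi}=O\big(|w_\xi|+|w_\xi||w^{II}_\xi|+G+r(\theta)|\zeta|+e^{-\rho|\xi|}|\chi|\big),
\]
with $B$ diagonal and positive. Multiply by $-w^{II}_{\xi\xi}$ and use $\||w_\xi||w^{II}_\xi|\|\le C\delta\|w^{II}_\xi\|_{H^1}$. Then
\begin{equation}\label{EII}
\frac d{dt}\|w^{II}_\xi\|^2+c\|w^{II}_{\xi\xi}\|^2\le C\big(\|\phi_\xi\|^2+D^0+|w|_*^2+\tau^{-3/2}\big).
\end{equation}
Combine \eqref{E0}--\eqref{EII} for the functional $M^2E_0+ME_1+\|w^{II}_\xi\|^2$, with $M$ large. Since $\|w\|_{L^\infty}^2\le C\delta\|w_\xi\|$, the last term of \eqref{E0} is bounded by an arbitrarily small multiple of $\|w_\xi\|^2$ plus $C(\tau^{-1}\log\tau)^{4/3}\le C\tau^{-5/4}$. A bounded integrating factor removes the term with $e^{-ct}$. This proves Proposition \ref{prop-E1}. \qed

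\subsection{Energy estimate II}
For Theorem \ref{thm-lag} we need a rate of decay near the front. Let $b_*>0$ and $\ell\ge L\geq R_0$. With a large fixed $M_1$, define
\[
N=\frac34\Big(1+\frac b{b_*}\Big),\qquad
\Omega=\begin{cases}t^N,&\xi\le L,\\(t+M_1(\xi-L))^{3/4},&\xi\ge L,\end{cases}
\qquad V=\Omega^{1/2}w.
\]
Thus $\Omega=t^{3/4}$ on $[-L,L]$ and $\Omega=1$ behind the fan.

\begin{proposition}\label{prop-E2}
Let $w$ be a global solution with $\|w\|_{H^1}\le\delta$, $\int_0^\infty\|w_\xi\|^2dt<\infty$ and $\xi w(0)\in H^1(0,\infty)$. Then for $t\ge t_0$ there is a functional $\tilde E\ge c_0\int\Omega(|w|^2+\varpi\zeta^2)$ such that
\begin{equation}\label{E2}
\tilde E'+c_0D_L(V)+c_0\int_{\xi<0}\big(\Omega|w_\xi|^2+\Omega_\xi|w^\perp|^2\big)\le C_0|V|_*^2+C't^{-3/4}.
\end{equation}
Only $t_0$ and $C'$ depend on $L$, $\ell$ and the solution.
\end{proposition}

\begin{proof}
We repeat \S\S\ref{step-gas}--\ref{step-fin} with every multiplier multiplied by $\Omega$. The weighted norms are finite on bounded time intervals, by the same estimates with truncated weights and Gronwall's inequality. Let $\cD$ denote the sum of all the dissipation terms, and let $o(1)$ refer to $t\to\infty$.

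Apart from the residual, the old terms are estimated as before, with $|V|_*$ in place of $|w|_*$; note that $t^{3/8}|\eta|\le C|V|_*$. Terms $\Lambda(t)\tilde E$ with $\Lambda$ integrable are removed by an integrating factor, which is close to $1$ if $t_0$ is large. It remains to treat the derivatives of $\Omega$, which are $O(t^{-1}\log t)\Omega$, and the residual.

\emph{Ahead of the front.} For $\xi>L$ we have $\partial\Omega=-(\sigma-1/M_1)\Omega_\xi$. As the flow is supersonic, this yields the additional dissipation $c\int\omega\Omega_\xi|w|^2$. The viscous cross terms are $o(1)\cD$.

\emph{Behind the front.} For $\xi<0$,
\[
\partial\Omega=\frac Nt\Omega-(\sigma+b)\Omega_\xi,\qquad\Omega_\xi=\frac{3\log t}{4b_*}\,b_\xi\Omega.
\]
By \eqref{perp},
\[
\Omega_\xi\big((\sigma+b)\cH-\hat p\psi\big)\ge c\,\Omega_\xi|w^\perp|^2-C\Omega_\xi\big(\|w\|_{L^\infty}+\jb\xi^{-1}\big)|w^g|^2.
\]
The function $t^{-1}\log t\,\|w\|_{L^\infty}$ is integrable, because $\int\|w\|_{L^\infty}^4dt<\infty$. Splitting at $|\xi|=\log^2t$ shows that the term with $\jb\xi^{-1}$ contributes $o(1)(\cD+|V|_*^2)$. So does $\Omega_\xi J$.

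When $w^\perp=0$, the quadratic parts of $\cH$ and $P$ are $\psi^2$ and $(\gamma+1)\psi^2/(2v^a)$. By \eqref{uxi}, for small $\delta$, large $\ell$ and large $t$, we therefore have
\begin{equation}\label{sharp}
\Omega(u^a_\xi-\bar u')P+\tfrac c2\Omega_\xi|w^\perp|^2\ge\tfrac9{10}\,b_\xi\Omega\cH.
\end{equation}

We compare this with the growth term $t^{-1}N\Omega\cH$. Let $I_t=[-2\ell-b_*t,0]$; to its left $N=0$. Where $tg\ge15\ell$, \eqref{bxi} gives $b_\xi\ge15/(16t)$, hence $N/t\le\frac45b_\xi$, and \eqref{sharp} wins. The rest of $I_t$ consists of two end intervals. By the monotonicity of $g$, we have $|b|\le15\ell/t$ on the front one and $b+b_*\le15\ell/t$ on the rear one. Both therefore have length at most $17\ell$. The growth term contributes $o(1)|V|_*^2$ on the front interval. It contributes $C't^{-2}\tilde E$ on the rear one, where $N\le C'/t$.

In the estimate for $\zeta$, the growth term is dominated in the same way by the new dissipation $c\int\varpi\Omega_\xi\zeta^2$. The factor $2$ in \eqref{varpi} leaves room for the viscous cross term.

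Since $\Omega_\xi^2/\Omega=o(1)b_\xi\Omega$ for $\xi<0$, and the end intervals have bounded length, we also obtain
\begin{equation}\label{Dcontrol}
\|V_\xi\|^2+t^{-1}\|V^g\|_{L^2(I_t)}^2\le C\cD.
\end{equation}
The new terms in \S\S\ref{step-K}--\ref{step-fin} are bounded by
\[
C\int(|\partial\Omega|+\Omega_\xi)|w_\xi|\big(|w^g|+|w_\xi|+|w^{II}_{\xi\xi}|\big)=o(1)\cD.
\]

\emph{The residual.} In the derivative estimates it contributes $Ct^{3/4}\tau^{-3/2}$. In the zeroth order estimates we must bound $\int\Omega(|\cR|+|b_{\xi\xi}|)|w^g|$. Behind the fan $\Omega=1$, and the integral there is $O(1/t)$. On $I_t$ we have $|\cR|\le C'(|b_{\xi\xi}|+t^{-1}\jb\xi^{-1})$. By \eqref{Dcontrol} and \eqref{hardy},
\[
\|V^g\|_{L^\infty(I_t)}\le Ct^{1/4}\cD^{1/2},\qquad
\|V^g\|_{L^2(I_t)}\le Ct^{1/2}\cD^{1/2},
\]
and $|V|\le C\jb\xi^{1/2}(\cD^{1/2}+|V|_*)$. Use the first bound for $b_{\xi\xi}$. For $t^{-1}\jb\xi^{-1}$ use the second where $|\xi|\ge\sqrt t$ and the third where $|\xi|\le\sqrt t$. As $\Omega^{1/2}\le t^{3/8}$, each piece is at most $C't^{-3/8}(\cD^{1/2}+|V|_*)$. The same bound holds for $\int\varpi\Omega|\cR_4\zeta|$. Young's inequality gives \eqref{E2}.
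\end{proof}

\section{Stability analysis}

Take $c_0,C_0$ common to Propositions \ref{prop-E1} and \ref{prop-E2}. Then fix $L\ge R_0$ and $\delta_1$ by Proposition \ref{prop-close}. After that we choose $\delta$ small, $\ell\ge L$ large, and $\delta_0$ small, in this order.

\subsection{Nonlinear argument}

\begin{proof}[Proof of Theorem \ref{thm-stab}]
The standard local theory for \eqref{rNS} (cf.\ \cite{Ch}) gives a unique solution with $w\in C_tH^1$, $w^{II}\in L^2_tH^2$ and $w_t\in L^2_tL^2$. It continues as long as $\|w\|_{H^1}$ stays small. The equation defining $X$ is an ordinary differential equation with Lipschitz right side.

Suppose that $\|w\|_{H^1}\le\delta$ on $[0,T]$. On $(-L,L)$ we have $W^a=\bar W$, so
\[
|w_t-\cL_\pi w|\le|\eta||w_\xi|+C|w|\big(|w|+|w_\xi|+|w^{II}_{\xi\xi}|\big)+C|w_\xi||w^{II}_\xi|.
\]
By Sobolev embedding,
\begin{equation}\label{nonlin}
\|w_t-\cL_\pi w\|_L^2\le C_L\delta^2\Big(\|w_\xi\|_L^2+\|w^{II}_{\xi\xi}\|_L^2+\|w\|_L^2\Big).
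\end{equation}
Thus \eqref{hyp2} holds for $V=w$, and \eqref{hyp1} holds by \eqref{E1}. Proposition \ref{prop-close} gives
\[
\sup_{[0,T]}E+\int_0^T|w|_*^2\le C\big(E(0)+\ell^{-1/4}\big).
\]
Our choice of $\ell$ and $\delta_0$ then yields $\|w\|_{H^1}\le\delta/2$. By continuous induction the solution is global, and integration of \eqref{E1} gives \eqref{mainest}.

The function $\|w_\xi\|^2$ is integrable. By \eqref{EII} and $\partial\phi_\xi=\psi_{\xi\xi}+\eta v^a_{\xi\xi}$, its derivative is bounded above by an integrable function. So it tends to zero. Hence $\|w\|_{L^\infty}\to0$ and $\dot X\to s$. Finally, $|s+b(t,\xi)-a^T(s+\xi/t)|\le2\ell/t$, which gives \eqref{conv}.
\end{proof}

\subsection{Position of the front}
We use the following theorem of Widder \cite{Wi}. Let $\mathsf k(t,y)$ be the heat kernel of $\partial_t-\nu\partial_y^2$. Every nonnegative solution on $t,y>0$ has the form
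\begin{equation}\label{widder}
\int_{(0,\infty)}\big(\mathsf k(t,y-y')-\mathsf k(t,y+y')\big)dm_1(y')
+\int_{[0,t)}\frac y{t-t'}\,\mathsf k(t-t',y)\,dm_2(t'),
\end{equation}
where $m_1,m_2$ are nonnegative measures. For $t>0$, $m_2$ is the weak boundary value at $y=0$.

\begin{proof}[Proof of Theorem \ref{thm-lag}]
Constants may now depend on the solution. Put
\[
\nu=\frac\beta{2v_-},\qquad n_0=\frac{4sv_-}{\gamma+1},\qquad x_*(t)=X(t)-st.
\]

\emph{Step 1: decay.} On $(-L,L)$ we have $V=t^{3/8}w$, so \eqref{nonlin} gives \eqref{hyp2} for large $t$. By Propositions \ref{prop-close} and \ref{prop-E2},
\begin{equation}\label{rate}
\tilde E(T)+\int_{t_0}^T\!\!\int_{\xi<0}\big(\Omega|w_\xi|^2+\Omega_\xi|w^\perp|^2\big)\le CT^{1/4}.
\end{equation}
Estimate \eqref{E0} remains true, uniformly in $L'$, if the weight on $\xi>0$ is replaced by $(1+k_0\min\{\xi,L'\})^2$. Letting $L'\to\infty$, we get $\sup_t\int_0^\infty\xi^2|w|^2<\infty$. Since $\|w\|_{L^\infty}\to0$, it follows that
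\begin{equation}\label{L1}
\int_0^\infty|w(t,\xi)|\,d\xi\to0.
\end{equation}

\emph{Step 2: rescaling.} Write $f^\lambda(t,y)=\lambda f(\lambda^2t,\lambda y)$ on $\mathcal Q=\{t>0,\ y<0\}$, and let $\lambda\to\infty$. For $|\xi|\le M\sqrt t$ we have $t^{-3/4}\Omega\to1$. If also $\xi\le-\sqrt t/M$, then $\Omega_\xi\ge ct^{-1/4}\log t$ and $\varpi\ge e^{c\sqrt t}$. Hence \eqref{rate} gives, for large $\lambda$,
\begin{equation}\label{scaled}
\int_{-M}^0|w^\lambda(t,y)|^2dy\le Ct^{-1/2},
\end{equation}
locally uniformly in $t$ and with $C$ independent of $M$. It also shows that $\partial_yw^\lambda$ is bounded in $L^2_{\rm loc}(\mathcal Q)$, and that $(w^\perp)^\lambda$ and $\lambda z^\lambda$ tend to zero there. By \eqref{mainest}, $\eta^\lambda\to0$ in $L^2_{\rm loc}(0,\infty)$. Finally,
\[
(U^a-U_-)^\lambda\to\frac{2v_-}{\gamma+1}\Big(\frac{2\nu}{|y|}+\frac yt\Big)\mathbf e
\]
locally uniformly, with locally bounded $y$-derivatives.

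For $\xi<0$ define
\[
\Phi(t,\xi)=\int_\xi^\infty\big(n-n_+\mathbf 1_{\xi'>0}\big)d\xi'-n_+x_*(t).
\]
By \eqref{sonic}, $\Phi_\xi=-n$ and $\Phi_t=j-\eta n$. Let $\Phi_\lambda(t,y)=\Phi(\lambda^2t,\lambda y)-\Phi(\lambda^2,-\lambda)$. Locally in $\mathcal Q$, the derivative $\partial_y\Phi_\lambda$ is bounded in $L^\infty_tL^2_y\cap L^2_tH^1_y$, and $\partial_t\Phi_\lambda$ is bounded in $L^2_tL^1_y$. Along a subsequence, therefore, $\Phi_\lambda\to\Psi$ locally uniformly, and by interpolation $n^\lambda\to-\Psi_y$ in $L^2_{\rm loc}$.

Since $(w^\perp)^\lambda\to0$ and $dn(W_-)\mathbf e=2s$, we deduce that $(U-U_-)^\lambda\to-\Psi_y\mathbf e/(2s)$ in $L^2_{\rm loc}$. We may now pass to the limit in \eqref{nj}, and find
\[
\Psi_t=\frac{\Psi_y^2}{2n_0}+\nu\Psi_{yy}.
\]
So $\varphi=\exp(\Psi/(2\nu n_0))$ is a positive solution of $\varphi_t=\nu\varphi_{yy}$ on $\mathcal Q$.

\emph{Step 3: identification.} Evaluate $\Phi$ using $W=W^a+w$, \eqref{L1} and \eqref{scaled}. There are constants $c_\lambda$ such that, locally uniformly in $\mathcal Q$,
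\[
\Big|\Phi_\lambda-c_\lambda+n_+x_*(\lambda^2t)-n_0\Big(2\nu\log|y|-\frac{y^2}{2t}\Big)\Big|\le Ct^{-1/4}|y|^{1/2}+o(1).
\]
Taking $|y|$ small, we see that $c_\lambda-n_+x_*(\lambda^2t)$ converges locally uniformly along the subsequence. Call its limit $2\nu n_0\log\mathcal A(t)$. Then
\[
\varphi=\mathcal A(t)\,|y|\exp\Big(-\frac{y^2}{4\nu t}+O\big(t^{-1/4}|y|^{1/2}\big)\Big).
\]
Compare this with \eqref{widder}, applied in the variable $|y|$. The behavior as $|y|\to\infty$ forces $m_1=0$, and the behavior as $y\to0$ forces $m_2$ to be concentrated at $t'=0$. Thus $\mathcal A$ is a constant multiple of $t^{-3/2}$.

The ratio $\mathcal A(2)/\mathcal A(1)$ does not depend on the subsequence. Therefore, by \eqref{nplus},
\[
x_*(2T)-x_*(T)\to-\frac{3\nu n_0}{|n_+|}\log2=-K\log2\qquad(T\to\infty).
\]
Summation over dyadic intervals completes the proof.
\end{proof}

\section{Spectral stability for small heat release}\label{sec-weak}

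In this section we prove Theorem \ref{thm-weak}. We use the variable $y=\tilde\eps\xi$, and primes on $H$, $Y$ and $f$ denote $y$-derivatives. Constants $C$ are independent of $k$ and $\eps$, constants $C_k$ are independent of $\eps$, and $o(1)$ tends to zero when first $\eps\to0$ and then $k\to0$. Let $\mathfrak m(y)=\frac14\operatorname{sech}^2(y/2)$, a probability density.

\subsection{The profile}

\begin{lemma}\label{lem-weak}
For small $k$ and $\eps\le\eps_0(k)$ there is a profile satisfying (H1) and (H2). Write $\bar u=u_-+\eps H(y)$, normalized by $H(0)=0$. Then:

(i) $|\bar U-U_-|\le C\eps$, $|\bar z|\le C$, $|\bar z_y|\le C_ke^{-3k|y|/4}$, and
\[
\eps|\bar U_\xi|+|\bar U_{\xi\xi}|+|\bar S_\xi|+qr(\bar\theta)|\bar z|\le C_k\eps^3\jb y^{-2}.
\]

(ii) Along the profile, $r_0=1$ for $y\le0$ and $r_0=0$ for $y\ge C$, and the derivative of $r_0$ vanishes in both regions.

(iii) The positive and negative parts of $H'$ satisfy
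\[
\int(H')_+\le1+o(1),\qquad\int\jb y\,|(H')_--2\mathfrak m|=o(1).
\]
\end{lemma}

\begin{proof}
In \eqref{ode} use the variables $H=h/\eps$, $Y$, $(\theta-\theta_--mh)/\eps^2$ and $(z-Y)/\eps$. The system is then smooth in $\eps$, and $(H,Y)$ are slow. At $\eps=0$ the other two variables satisfy linear equations with the negative rates $-(Rm/\mu+sc_vv_-/\kappa)$ and $-sv_-^2/d$.

By Fenichel's theorem \cite{Fe}, over a compact set of $(H,Y)$ there is a locally invariant graph, of any prescribed finite smoothness in $(H,Y,\eps)$, which contains the rest points. By \eqref{comb}, the flow on it is an $O(\eps)$ perturbation of
\begin{equation}\label{slow}
H'=\tfrac12(H^2-Y),\qquad Y'=kr_0(H)Y.
\end{equation}
These are the profile equations of a model of Rosales--Majda type \cite{RM}.

Consider the orbit of \eqref{slow} that tends to $(-1,1)$ along $\{Y=1,\ H>-1\}$. As $k\to0$ it converges locally to $(-\tanh(y/2),1)$. Follow it backward from $H(0)=0$. While $H'<0$ we have $0<H^2<Y$, with $H$ increasing and $Y$ decaying exponentially. So $H'$ vanishes at some $y_0<0$, where $H\le1$. This zero is unique, since $H''=-Y'/2<0$ at any zero with $H>0$. For $y<y_0$ we thus have $H>\sqrt Y$ and $0<H'\le H^2/2$. Hence $H\to0$ as $y\to-\infty$, but not exponentially.

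On $(y_0,-1)$ we have $(-H')'\ge H\cdot(-H')\ge c(-H')$. So $(H')_-\le Ce^{-c|y|}$ uniformly in $k$. This proves (ii) and (iii) for \eqref{slow}.

Now fix $k$ and let $\eps>0$ be small. The point $(-1,1)$ remains a rest point, and the line $Y=1$ remains invariant below ignition. By the proof of Lemma \ref{lem-profile}, the origin remains a saddle-node. Its eigenvalues are $0$ and $k+O(\eps)$, and its quadratic coefficient is $\frac12+O(\eps)$. By continuous dependence, the backward orbit enters its open nodal sector. It therefore converges to the origin along the center direction, with $H'>0$, and the tail bounds of Lemma \ref{lem-profile} hold in the variable $y$, uniformly in $\eps$. For $y\le0$ the $(z,Y)$ equations are linear, and their bounded solutions decay at the rate $k+O(\eps)$. This gives (H1), (H2) and (i)--(iii).
\end{proof}

\subsection{The eigenvalue estimate}
We now use a different feedback. Put
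\[
f=\frac{\mu\psi+\kappa m\chi/\theta_-}\beta,\qquad
\bar f=\int f\,\mathfrak m\,dy,\qquad\eta(w)=\frac{\gamma+1}{v_-}\,\bar f.
\]
By Lemma \ref{lem-weak} and the local convergence of $H$ to $-\tanh(y/2)$, we have $\eta(\bar W')<0$. Let $\cL w_0=\lambda w_0$ with $\Re\lambda\ge0$. Then
\[
w=w_0+\frac{\eta(w_0)}{\lambda-\eta(\bar W')}\bar W'
\quad\text{satisfies}\quad\lambda w=\cL w+\eta(w)\bar W'.
\]
To prove (D) it is enough to show that $w=0$.

We apply the linearized energy identities to the real and imaginary parts of $e^{\lambda t}w$ and add them. The time derivatives become nonnegative multiples of $\Re\lambda$ and are dropped. Below, products stand for real parts of Hermitian products, and $w^\perp$ for its linearization. Set
\[
\cD=\frac1\beta\int\Big(\mu\psi_y^2+\frac\kappa{\theta_-}\chi_y^2\Big)dy,\qquad
\tn w^2=\cD+\int\jb y^{-2}|w^g|^2dy.
\]
By the Cauchy--Schwarz inequality, $\int(f')^2\le\cD$.

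\emph{The reactant.} The function $\Xi=\eps\zeta$ satisfies
\[
\frac\lambda{s\tilde\eps}\Xi-\Xi_y-\Big(\frac{d\tilde\eps}{s\bar v^2}\Xi_y\Big)_y+kr_0\Xi
=-\frac km\,r_0'\bar z\chi+\frac\eps s\,\eta\bar z_y-\Big(\frac{2d\eps\tilde\eps}{s\bar v^3}\bar z_y\phi\Big)_y.
\]
Multiply by $\Xi$ times the weight equal to $e^{k|y|}$ for $y<0$ and to $1+\arctan y$ for $y>0$. (Truncate the weight at $-\infty$ and pass to the limit.) Transport and reaction give at least $\frac12\mathcal G$, where
\[
\mathcal G=k\int_{y<0}e^{k|y|}\Xi^2+\int_{y>0}\jb y^{-2}\Xi^2.
\]
The viscous cross term costs $C\eps\mathcal G$. By Lemma \ref{lem-weak}(ii), the first term on the right contributes at most $Ck\tn w\mathcal G^{1/2}$. Using (i) for the other two, after integrating the last by parts, we get
\begin{equation}\label{G}
\mathcal G\le(Ck^2+C_k\eps)\tn w^2.
\end{equation}
Since $e^{-k|y|}\le Ck^{-2}\jb y^{-2}$, it follows that
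\begin{equation}\label{react}
k\int\big(r_0|\chi||\Xi|+|r_0'|\chi^2\big)dy\le Ck^{-1/2}\mathcal G^{1/2}\tn w+Ck\tn w^2=o(1)\tn w^2.
\end{equation}

\emph{The gas.} Take the quadratic part of \eqref{ident}, with $W^a=\bar W$. Multiply it by $1+\sqrt\eps\arctan y$, integrate in $\xi$, and divide by $(\gamma+1)\eps/v_-$.

By \eqref{perp} and $s-a(\bar U)=O(\eps)$, the weight contributes at least
\[
c\eps^{-1/2}\int\jb y^{-2}|w^\perp|^2-o(1)\tn w^2.
\]
The reaction term is controlled by \eqref{react}, and $\mathrm{Err}$ by Lemma \ref{lem-weak}(i). In the two remaining terms we substitute $w^g=f\mathbf e+O(|w^\perp|+\eps|w^g|)$. Then $P$ becomes $(\gamma+1)f^2/(2v_-)$, and the shift term becomes $2\eta\bar u_\xi f$. The errors involving $w^\perp$ are absorbed by means of the factor $\eps^{-1/2}$. We obtain
\begin{equation}\label{form}
\cD+c\eps^{-1/2}\int\jb y^{-2}|w^\perp|^2+\int H'\big(\tfrac12f^2-2\bar ff\big)dy\le o(1)\tn w^2.
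\end{equation}

Where $H'>0$ we use $\frac12f^2-2\bar ff\ge-2\bar f^2$. Where $H'<0$ we replace $H'$ by $-2\mathfrak m$, using Lemma \ref{lem-weak}(iii) and $f^2\le C\jb y\tn w^2$. Up to $o(1)\tn w^2$, the last integral in \eqref{form} is then at least
\[
-2\bar f^2-\int f^2\mathfrak m+4\bar f^2=\bar f^2-\int(f-\bar f)^2\mathfrak m\ge\bar f^2-\frac12\int(f')^2.
\]
The final inequality states, in the variable $\tanh(y/2)$, that the first nonzero Legendre eigenvalue is $2$. Thus
\[
\tfrac12\cD+\bar f^2+\int\jb y^{-2}|w^\perp|^2\le o(1)\tn w^2.
\]
By Hardy's inequality the left side is at least $c\tn w^2$, with $c$ independent of $k$ and $\eps$. Hence $w^g=0$, and \eqref{G} gives $\zeta=0$. This proves (D) and Theorem \ref{thm-weak}. \qed

\end{document}
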